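\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\N{\mathcal N}\def\G{\mathcal G}
\def\M{\mathcal M}\def\V{\mathcal V}\def\B{\mathcal B}\def\F{\mathcal F}
\def\Cs{\mathcal C}\def\Os{\mathcal O}\def\Hs{\mathcal H}\def\Ss{\mathcal S}
\def\QQ{\mathbb Q}\def\loc{\mathrm{loc}}
\def\Lotimes{\overset{L}{\otimes}}
\def\uHom{\operatorname{\mathcal H\mathit{om}}}
\def\uEnd{\operatorname{\mathcal E\mathit{nd}}}
\def\uExt{\operatorname{\mathcal E\mathit{xt}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
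\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Minimal noncommutative resolutions of threefolds]{Minimal noncommutative
resolutions of threefolds without crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a $\QQ$-factorial terminal threefold whose singular points are of type
$cA_1$ or are quotient singularities. If $X$ is singular, it has no projective crepant
resolution. We show that it nevertheless has a noncommutative resolution, given at the
$cA_1$ points by Auslander algebras, whose derived category embeds in that of
\emph{every} projective resolution of $X$. If $X$ is projective and $K_X$ is nef, this
category embeds in that of every smooth projective threefold birational to $X$.
In particular, Kuznetsov's categorical resolution of a factorial nodal threefold is
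contained in all projective resolutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
We work over $\mathbb C$. For a coherent sheaf of algebras $\Lambda$ on a variety,
$D(\Lambda)$ denotes the derived category of quasi-coherent right $\Lambda$-modules and
$D^b(\Lambda)$ the bounded derived category of coherent ones.

Bondal and Orlov \cite[\S5]{BO} and Kuznetsov \cite[\S4]{Ku} conjectured that a singular
variety has a \emph{minimal} categorical resolution, that is, one which embeds in all the
others, and that crepant resolutions are minimal when they exist. \v Spenko and Van den
Bergh \cite{SVdB} supported the second assertion by embedding the noncommutative crepant
resolutions (NCCRs) given by equivariant vector bundles in one particular stacky
resolution of a quotient variety, the Kirwan resolution.

If arbitrary categorical resolutions are allowed, the conjectures are false. Hu and
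Schimpf \cite{HS} construct a counterexample by regluing the derived category of a crepant
resolution along an autoequivalence. The geometric part of the problem remains:
\begin{quote}
\emph{Is there one categorical resolution of $X$ which embeds in $D^b(Y)$ for every
projective resolution $Y\to X$?}
\end{quote}
For surfaces the minimal resolution gives the answer. In dimension three the minimal model
program ends with $\QQ$-factorial terminal singularities. These have no projective crepant
resolution, and in the Gorenstein case no NCCR either \cite{VdB2}. We answer the question
for the first infinite family of such Gorenstein singularities.

\subsection{The Auslander order}
A terminal singularity of \emph{type $cA_1$} is one which is formally isomorphic to
\begin{equation}\label{eq:An}
xy=z^2-w^{n+1},\qquad n\ge1 .
\end{equation}
Its completed local ring has finitely many indecomposable maximal Cohen-Macaulay (CM)
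modules. We write $\X$ for the canonical covering stack of a terminal threefold $X$, and
refer to \S\ref{sec:stack} for the notion of a CM generator.

\begin{definition}\label{def:aus}
Let $\N_0$ be a CM generator on $\X$ which is locally free away from the $cA_1$ points, and
whose completion at each $cA_1$ point has every indecomposable CM module as a summand. We
call $\Lambda=\uEnd(\N_0)$ the \emph{Auslander order} of $X$.
\end{definition}

This sheaf of algebras on $X$ exists and is unique up to Morita equivalence
(\S\ref{sec:cA1}). If all singular points of $X$ are of type $cA_1$ or are quotient
singularities, then $\Lambda$ has finite global dimension, so it is a noncommutative
resolution of $X$. We put $\Os_\Lambda=\uHom(\N_0,\Os_\X)$.

\subsection{The embedding}
Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be threefolds which are projective over a quasi-projective variety $S$ and
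birational over $S$. Assume that $Y$ is smooth, that $X$ is $\QQ$-factorial and terminal,
and that $K_X$ is nef over $S$. Let $\Lambda$ be the Auslander order of $X$. Then there is
an $S$-linear fully faithful functor
\[
\Phi:D(\Lambda)\hookrightarrow D(Y),\qquad \Phi(\Os_\Lambda)\cong\Os_Y .
\]
It preserves perfect complexes, and it has a right adjoint which sends $D^b(Y)$ to
$D^b(\Lambda)$. In particular, if $X$ has only $cA_1$ and quotient singularities, there is a
semi-orthogonal decomposition $D^b(Y)=\langle D^b(\Lambda)^\perp,D^b(\Lambda)\rangle$.
\end{theorem}

The cases where $X\to S$ is birational and where $S$ is a point read as follows.

\begin{corollary}\label{cor:res}
Let $S$ be a quasi-projective threefold with rational singularities, and let $X\to S$ be a
relative minimal model with only $cA_1$ and quotient singularities. Then $D^b(\Lambda)$ is a
categorical resolution of $S$ which embeds in $D^b(Y)$, compatibly with pullback from $S$,
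for every projective resolution $Y\to S$.
\end{corollary}

\begin{corollary}\label{cor:min}
Let $X$ be a projective minimal threefold with only $cA_1$ and quotient singularities. Then
$D^b(\Lambda)$ is a semi-orthogonal component of the derived category of every smooth
projective threefold birational to $X$.
\end{corollary}

When $X$ has only nodes, $D^b(\Lambda)$ is one of the weakly crepant resolutions
of \cite{Ku} inside the blowup of the nodes (\S\ref{sec:example}).

\begin{remark}\label{rem:sharp}
The theorem does not follow from the analytic type of the singularities. A factorial nodal
threefold has small resolutions by algebraic spaces, and $D^b(\Lambda)$ has no $X$-linear
embedding in these (\S\ref{sec:example}). So both the projectivity of $Y$ and the
$\QQ$-factoriality of $X$ are needed. Nor can nefness of $K_X$ be weakened to an inequality
$K_X\le K_Y$, even for smooth $X$, by the counterexamples of N.~Zhang and
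S.~Zhang \cite{ZZ}.
\end{remark}

\begin{remark}
We do not settle the question for all terminal singularities. At singular points of $\X$
other than $cA_1$ points of $X$, the order $\Lambda$ has infinite global dimension, and
Theorem~\ref{thm:main} gives only a partial resolution there.
\end{remark}

\subsection{Earlier work}
Threefold flops induce derived equivalences \cite{Br,Ch,Ka02,VdB1}. Embeddings for Francia
flips and for toroidal flips are due to Kawamata (see \cite{Ka17}, and also \cite{AC}), who
identifies non-quotient singularities as the obstacle to following a general minimal model
program. Chen and N\'u\~nez \cite[\S4]{CN} ask what should replace the derived category of
a minimal model with Gorenstein singular points, giving $cA_1$ points as their example.
Corollary~\ref{cor:min} provides an answer for these points.

Small categorical resolutions of nodes and cusps are studied in \cite{Ku,KS,CGL,Fi}, each
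inside a fixed blowup. Minimal resolutions of terminal threefolds are studied from the
birational side by H.-K.~Chen \cite{HKC}.

\subsection{Outline of the proof}
We run a minimal model program from $Y$ to $X$ and follow it backwards. On each intermediate
model we carry the endomorphism sheaf of a CM generator. On the smooth variety $Y$ such a
sheaf of algebras is Morita equivalent to $\Os_Y$.

Each step is crossed in two moves. We first descend to the base of the contraction
(\S\ref{sec:down}), using universal extensions as in \cite{VdB1,HP}. We then lift to the
larger model (\S\ref{sec:up}), choosing the extension across an exceptional divisor by a
slope condition in the spirit of \cite{La,CS}.

The resulting functor can fail to be fully faithful only in degree one, and the failure is
measured by a space $H_0$ of extensions between CM modules. For rigid modules, such as those
underlying NCCRs of isolated singularities \cite{IW}, this space is trivially zero. The
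module defining $\Lambda$ is far from rigid, and the main point is that $H_0$ still vanishes
(\S\ref{sec:defect}). This follows from Auslander-Reiten theory once we know that the set of
almost split sequences which stay exact on the larger model is stable under the
Auslander-Reiten translation. Projectivity and $\QQ$-factoriality give this symmetry.

\section{Notation and conventions}
Until the proof of Theorem~\ref{thm:main}, all varieties are projective. We use the standard
results of the threefold minimal model program \cite{KM}. A functor is $S$-linear if it
commutes with tensoring by perfect complexes pulled back from $S$. We write $\add A$ for the
category of summands of finite sums of copies of $A$, and we put $A^\vee=\uHom(A,\Os)$ and
$A^D=R\!\uHom(A,\Os)$. For a closed subset $W$, the symbols $\Hs^i_W$ and $\Ext^i_W$ denote
local cohomology sheaves and Ext groups with support in $W$.

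\section{Generalities}

\subsection{The canonical covering stack}\label{sec:stack}
Let $X$ be a $\QQ$-factorial terminal threefold. Locally, $\X$ is the quotient stack of the
index one cover of $X$ by its cyclic Galois group. It is Gorenstein and has finitely many
singular or stacky points. We denote its dualizing line bundle by $\omega$. Every Weil
divisor is Cartier on $\X$ \cite[Corollary 5.2]{Ka88}. Pushforward from $\X$ to $X$ is exact
and compatible with Grothendieck duality, and we suppress it from the notation.

Fix $m>0$ with $mK_X$ Cartier and put $\V=\bigoplus_{j=0}^{m-1}\omega^j$. Every character of
every stabilizer occurs in $\V$. A \emph{CM generator} is a CM sheaf $\N$ on $\X$ such that
$\V\in\add\N$ locally on $X$. It gives a sheaf of algebras $\Gamma=\uEnd(\N)$ on $X$, a
locally projective module $\Os_\Gamma=\uHom(\N,\Os_\X)$, and a functor
\[
e=-\Lotimes_\Gamma\N:D(\Gamma)\to D(\X)
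\]
with right adjoint $R\!\uHom(\N,-)$.

We will use duality in the following form. Let $X\to Z$ be a birational morphism and $z\in Z$
a closed point with fibre $X_z$. After base change to $R=\widehat\Os_{Z,z}$, Grothendieck
duality and local duality give
\begin{equation}\label{eq:duality}
H^i(\X,A)^*\cong\Ext^{3-i}_{X_z}(A,\omega)
\end{equation}
for every right bounded complex $A$ with coherent cohomology. Here $(-)^*$ is the Matlis
dual.

\subsection{Local modules}
For a sheaf $\N$ on $\X$, let $\N_\loc$ be the sum of its completed stalks at the singular
points of $\X$, regarded as equivariant modules. The equivariant CM modules at these points
form a Krull-Schmidt category. Its stable category is the product of the local singularity
categories \cite{Bu}. Two CM generators with the same category $\add\N_\loc$ have Morita
equivalent endomorphism sheaves.

For an exact sequence $\eta:0\to A\to E\to B\to0$ in $\add\N_\loc$ we put
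\[
F(\eta)=\coker\bigl(\Hom(\N_\loc,E)\to\Hom(\N_\loc,B)\bigr).
\]
This is a $\Gamma$-module of finite length. It is isomorphic to the submodule of
$\Ext^1(\N_\loc,A)$ formed by the pullbacks of $\eta$.

\subsection{Singularities of type $cA_1$}\label{sec:cA1}
The following facts about the complete local ring \eqref{eq:An} follow by Kn\"orrer
periodicity from the case of curves \cite[Chapters 3, 9, 12]{Yo}.
\begin{itemize}
\item There are finitely many indecomposable CM modules.
\item Each non-free indecomposable $N$ is the end term of an almost split sequence
$0\to\tau N\to E\to N\to0$, where $\tau N$ is the syzygy of $N$ and $\tau^2N\cong N$.
This sequence is a pullback of every nonzero element of $\Ext^1(A,\tau N)$, for $A$ a CM
module.
\item If $n$ is even, then $\tau N\cong N$ for all $N$. If $n=2k-1$, the same holds except
for the two ideals $(x,z\pm w^k)$, which are exchanged. In that case the class group is
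$\mathbb Z$, these ideals have classes $\pm1$, and the other indecomposables have class $0$.
\end{itemize}

Choose a system of parameters $\mathbf t$ which annihilates the stable endomorphism ring of
$N$. Then $N$ is a summand of the third syzygy of the finite length module $N/\mathbf tN$.
Thus a sheaf $\N_0$ as in Definition~\ref{def:aus} is obtained by adding $\V$ to the third
syzygy of a suitable sheaf of finite length. The order $\Lambda$ has finite global dimension
at the $cA_1$ points by \cite{Le}. At a quotient singularity it is Morita equivalent to the
skew group ring of a regular ring.

Let $\Ss$ be the set of simple $\Lambda$-modules $s$ which correspond to non-free
indecomposable summands $N_s$ of $\N_{0,\loc}$. Then $\tau$ acts on $\Ss$, and $s=F(\eta_s)$
for the almost split sequence
\[
\eta_s:0\to N_{\tau s}\to E_s\to N_s\to0 .
\]
This sequence gives the minimal projective resolution of $s$ over the completion of
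$\Lambda$. Hence
\begin{equation}\label{eq:ext2}
\Ext^2_\Lambda(s,\tau s)\neq0 .
\end{equation}

\begin{lemma}\label{lem:numerical}
Assume that $X$ is $\QQ$-factorial. Then $\chi(s,K)=\chi(\tau s,K)$ for all $s\in\Ss$ and
$K\in D^b(\Lambda)$.
\end{lemma}

\begin{proof}
We may assume $\tau s\ne s$. Both numbers depend only on the stalk of $K$ at the point $p$
supporting $s$. As $\Lambda_p$ has finite global dimension, we may assume
$K_p=\Hom(\N_{0,p},A)$ for a CM module $A$ over the \emph{uncompleted} ring $\Os_{X,p}$.

The complex $\RHom(s,K)$ is obtained by applying $\Hom(-,\widehat A)$ to $\eta_s$. Since
$\eta_s$ is almost split, its cohomology lies in degree two and has dimension equal to the
multiplicity of $N_{\tau s}$ in $\widehat A$. So $\chi(s,K)-\chi(\tau s,K)$ is, up to sign,
the class of $\widehat A$ in $\mathbb Z$. This class is torsion, because $\Os_{X,p}$ is
$\QQ$-factorial. Hence it is zero.
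\end{proof}

\subsection{Steps}\label{sec:steps}
A \emph{step from $X$ to $Y$} is a diagram of birational morphisms over $S$
\[
X\xrightarrow{\ f\ }Z\xleftarrow{\ \pi\ }Y,
\]
with $X$ and $Y$ $\QQ$-factorial terminal threefolds, of one of the following two kinds.
\begin{enumerate}
\item $f$ is the identity and $\pi$ is the divisorial contraction of a $K_Y$-negative
extremal ray.
\item $Y\dashrightarrow X$ is a flip or a flop with base $Z$.
\end{enumerate}
We also write $f$ and $\pi$ for the morphisms from the stacks $\X$ and $\Y$.

In both cases $Z$ has rational singularities. The morphism $f$ has fibres of dimension at
most one and is an isomorphism over the complement of a finite set. We choose $m$ so that
$\omega_\X^m$ is $f$-generated. We have
\begin{equation}\label{eq:KV}
R^1f_*\omega_\X^j=0\qquad(j\ge0),
\end{equation}
by Kawamata-Viehweg vanishing for $j\geq1$ and by rationality of the singularities for $j=0$.

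In \S\ref{sec:down} and \S\ref{sec:up} we fix a step and an arbitrary CM generator $\N$ on
$\X$.

\section{Descending to the base of a step}\label{sec:down}

\begin{proposition}\label{prop:down}
There is a CM generator $\G$ on $\X$ with $\add\G_\loc=\add\N_\loc$ which has $\Os_\X$ as a
direct summand and has the following properties.
\begin{enumerate}
\item $R^1f_*(\G^\vee\otimes\G)=R^1f_*(\G^\vee\otimes\G\otimes\omega)=0$.
\item Put $\Gamma=\uEnd(\G)$ and $\Sigma=f_*\Gamma$. Then $Rf_*\Gamma=\Sigma$, and
$Rf_*:D(\Gamma)\to D(\Sigma)$ is an equivalence. Both it and its inverse preserve perfect
complexes and bounded coherent complexes.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be a CM sheaf and $H$ an ample line bundle on $Z$. The sheaf
$R^1f_*(A^\vee\otimes\omega^j)$ has finite length. For $n\gg0$ a set of generators lifts to
$H^1(\X,A^\vee\otimes\omega^j\otimes f^*H^n)$ and defines a locally split extension
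\[
0\to(\omega^j\otimes f^*H^n)^{\oplus k}\to A'\to A\to0 .
\]
By \eqref{eq:KV} we have $R^1f_*(A'^\vee\otimes\omega^j)=0$. Again by \eqref{eq:KV}, if
$i>j$ and $R^1f_*(A^\vee\otimes\omega^i)=0$, then the same holds for $A'$. We perform this
construction for $j=m-1,\dots,0$ in turn, taking $k=0$ when there is nothing to kill. The
result is a sheaf $\widetilde A$ with $R^1f_*(\widetilde A^\vee\otimes\V)=0$. For
$A=\omega^i$ only indices $j<i$ contribute. In particular $\widetilde\Os=\Os$.

Let $L$ be very ample on $X$. Choose $a$ so large that
$\N_1=\bigoplus_{i=0}^3\N\otimes L^{a+i}$ is a quotient of a sum of copies of $\V$, and put
\[
\G=\widetilde{\N_1}\oplus\bigoplus_{i=0}^{m-1}\widetilde{\omega^i}.
\]

Call a sheaf \emph{$\V$-generated} if, locally on $Z$, it is a quotient of a sum of copies
of $\V$. Since $\omega^m$ is $f$-generated, this property is preserved by $-\otimes\omega$.
Since $R^1f_*$ is right exact, $R^1f_*(\G^\vee\otimes-)$ vanishes on $\V$-generated sheaves
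and on their iterated extensions. Both $\G$ and $\G\otimes\omega$ are such extensions. This
proves (1).

The map $\G^\vee\otimes\G\to\Gamma$ has cokernel of finite length, so $Rf_*\Gamma=\Sigma$.
Thus the left adjoint $Lf^*:D(\Sigma)\to D(\Gamma)$ is fully faithful. To see that it is an
equivalence, suppose that $Rf_*K=0$, and work over an affine open subset of $Z$. The locally
split sequences above show that the thick subcategory generated by $\Gamma$ contains the
modules $\uHom(\G,\omega^i)$, by induction on $i$, and then also $\uHom(\G,\N_1)$. Hence
$K'=\uHom_\Gamma(\uHom(\G,\N),K)$ satisfies $Rf_*(K'\otimes L^{-a-i})=0$ for $0\le i\le3$.
Four consecutive powers of a very ample line bundle generate the derived category of a
quasi-projective threefold \cite[Theorem 4]{Or}. So $K'=0$, and $K=0$ by Morita equivalence.

An equivalence preserves compact objects, which here are the perfect complexes. Clearly
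$Rf_*$ preserves bounded coherent complexes. Conversely, let $K\in D^b(\Sigma)$. Then $Lf^*K$
is right bounded with coherent cohomology. As $f_*$ has cohomological dimension at most one,
$Rf_*$ kills the cohomology sheaves of $Lf^*K$ in sufficiently negative degrees. These
sheaves are therefore zero.
\end{proof}

From now on we replace $\N$ by $\G$. Put $M=f_*\G$. Since $f$ is small, $M$ is reflexive and
$\Sigma=\uEnd_Z(M)$.

For a closed point $z\in Z$, the phrase \emph{over $z$} will mean that we make the base
change to $R=\widehat\Os_{Z,z}$ without changing notation. In this situation $(-)_\loc$
involves only points above $z$, and $U$ denotes $\Spec R\setminus\{z\}$.

\begin{lemma}\label{lem:local}
The following hold over $z$.
\begin{enumerate}
\item The natural maps
$\Ext^1(\G_\loc,\G_\loc)\leftarrow\Ext^1_\X(\G,\G)\to H^1(U,\uEnd M)$ are bijective.
\item $\End(\G)$ surjects onto the stable endomorphism ring of $\G_\loc$. Consequently, the
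isomorphism classes of indecomposables in $\add\G$ which are not locally free correspond
bijectively to those of non-free indecomposables in $\add\G_\loc$.
\item Let $0\to G'\to E\to G\to0$ be exact, with $G,G'\in\add\G$ and
$E_\loc\in\add\G_\loc$. Then $E\in\add\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first map is bijective because $\Gamma$ has no higher cohomology. For the second we
need $\Ext^i_{X_z}(\G,\G)=0$ for $i=1,2$. For $i=1$ this holds because $X_z$ has codimension
at least two. For $i=2$, the group is dual to
$H^1(\G^\vee\Lotimes\G\otimes\omega)$ by \eqref{eq:duality}. The higher Tor sheaves have
finite support, so this vanishes by Proposition~\ref{prop:down}(1).

(2) The stable endomorphism ring is the cokernel of $\G^\vee\otimes\G\to\Gamma$. The image
of this map has no $H^1$, which gives surjectivity. The second assertion follows by lifting
idempotents, as $R$ is complete.

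(3) The cokernel of $\uHom(\G,E)\to\uHom(\G,G)$ is a quotient of a stable Hom space, so
$\Hom(\G,G)$ surjects onto it by (2). It follows that $H^1(\uHom(\G,E))=0$. In the same way
$H^1(\uHom(E,\G))=0$. Now $\uHom(\G,E)$ is a locally projective $\Gamma$-module. The proof
of Proposition~\ref{prop:down}(2) applies over $z$, and it shows that $P=\Hom(\G,E)$ is a
$\Sigma$-module of finite projective dimension with $\Ext^{>0}_\Sigma(P,\Sigma)=0$. Such a
module is projective. Hence $E\in\add\G$.
\end{proof}

\section{Lifting from the base of a step}\label{sec:up}

\subsection{Extending $M$ to $\Y$}

\begin{lemma}\label{lem:lattice}
There is a reflexive sheaf $\M$ on $\Y$ which agrees with $\pi^*M$ over the complement of a
finite subset of $Z$ and has the following properties for every closed point $z\in Z$.
\begin{enumerate}
\item $\Ext^i_{Y_z}(\M,\M)=\Ext^i_{Y_z}(\M,\M\otimes\omega)=0$ for $i\le1$.
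\item Let $A$ be a coherent subsheaf of $\Hs^1_{Y_z}(\M)$, and let $B$ be a quotient of $\M$
supported on $Y_z$. If $\chi(A\otimes L)=\chi(B\otimes L)$ for all line bundles $L$ on $\Y$,
then $A=B=0$.
\item $\pi_*\uEnd(\M)=\Sigma$, and the summand $\Os_Z$ of $M$ corresponds to a summand
$\Os_\Y$ of $\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with three observations.
\begin{itemize}
\item For torsion-free $\M'$ we have $\Ext^0_{Y_z}(\M,\M')=0$ and
$\Ext^1_{Y_z}(\M,\M')=\Hom(\M,\Hs^1_{Y_z}\M')$.
\item In (2) it is enough to show $A=0$. Then $B=0$ follows by taking for $L$ the products
of $\omega^j$ with large powers of an ample line bundle on $Y$.
\item Outside a finite subset of $Z$ the sheaf $M$ is locally free, so there
$R\pi_*\uEnd(\M)=\Sigma$. Hence (1) implies the equality in (3).
\end{itemize}

If all fibres of $\pi$ have dimension at most one, take $\M=(\pi^*M)^{\vee\vee}$. Then
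$\Hs^1_{Y_z}\M=0$ and we are done.

In the remaining case $\pi$ contracts a prime divisor $E$ to a point, and only the fibre
over that point needs attention. Fix an ample line bundle $H$ on $Y$. For a coherent sheaf
$A$ supported on $E$ write $\chi(A\otimes H^n)=a(A)n^2+b(A)n+c(A)$. If $\dim A=2$, put
$\mu(A)=b(A)/a(A)$. If $\dim A\le1$, then $a(A)=0$ and $b(A)\ge0$.

As $\rho(Y/Z)=1$, any line bundle $L$ on $\Y$ is numerically equivalent over $Z$ to $tH$
for some $t\in\QQ$. Then $\mu(A\otimes L)=\mu(A)+2t$ by Riemann-Roch, since the isolated
stacky points affect only constant terms. For $L=\omega$ and $L=\Os(E)$ we have $t<0$.

Put $\mu_0=\mu(\Os_E(E))$. We claim that $\pi^*M|_{\Y\setminus E}$ has a reflexive extension
$\M$ such that
\begin{itemize}
\item[(a)] every nonzero coherent subsheaf of $\Hs^1_E\M=\bigcup_n\M(nE)/\M$ has slope
$\le\mu_0$;
\item[(b)] every two-dimensional quotient of $\M$ supported on $E$ has slope $>\mu_0$.
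\end{itemize}
The subsheaves in (a) are pure of dimension two, because $\M$ is reflexive.

Start with any reflexive extension $\M_0$. Choose $n$ such that the Harder-Narasimhan
slopes of $\M_0(kE)|_E$ are all $\le\mu_0$ for $k>n$, and all $>\mu_0$ for $k\le-n$. Then
$\M_0(nE)$ satisfies (a). If a reflexive extension $\M\subset\M_0(nE)$ satisfies (a), then
the map $\M_0(-nE)\to\M_0(nE)/\M$ is zero for reasons of slope, so
$\M\supset\M_0(-nE)$. A reflexive extension is determined by its stalk at the generic point
of $E$. Therefore there is a minimal $\M\subset\M_0(nE)$ satisfying (a).

If (b) failed for this $\M$, it would have a pure semistable quotient of slope $\le\mu_0$.
The kernel would be reflexive and would still satisfy (a), contradicting minimality. This
proves the claim.

Since $-\otimes\omega$ lowers slopes, (a) and (b) give (1). In (2), if $A\ne0$ then $A$ and
$B$ have the same slope, which contradicts (a) and (b). Finally, the summand of $\M$
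corresponding to $\Os_Z$ has the form $\Os(kE)$. Here $k\ge0$ by (a) and $k\le0$ by (b).
\end{proof}

\subsection{The lifting functor}
We replace $\M$ by a CM approximation \cite{AB}. The sheaf $\uExt^i(\M,\Os)$ has finite
length for $i=1$ and vanishes for $i>1$. Let $\F$ be a sum of sufficiently many, sufficiently
positive twists of $\V_\Y$. Then $H^2(\uHom(\M,\F))=0$, so there is an extension
\begin{equation}\label{eq:approx}
0\to\F\to\Cs\to\M\to0
\end{equation}
for which $\F^\vee\to\uExt^1(\M,\Os)$ is surjective. Thus $\uExt^{>0}(\Cs,\Os)=0$, which
means that $\Cs$ is CM. Put
\[
\N'=\Cs\oplus\V_\Y,\qquad\Gamma'=\uEnd(\N'),\qquad\B=\uHom(\N',\M).
\]
Since $\uExt^1(\N',\F)=0$, applying $\uHom(\N',-)$ to \eqref{eq:approx} gives a locally
projective resolution of the $\Gamma'$-module $\B$. In particular $\B$ is perfect and
$e(\B)=\M$. By Lemma~\ref{lem:lattice}(3), $\pi^{-1}\Sigma$ acts on $\B$ from the left. We
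define
\[
\Psi:D(\Sigma)\to D(\Gamma'),\qquad K\mapsto\pi^{-1}K\Lotimes_{\pi^{-1}\Sigma}\B .
\]
This functor preserves perfect complexes and sends $Rf_*\Os_\Gamma$ to $\Os_{\Gamma'}$. Its
right adjoint $R\pi_*R\!\uHom_{\Gamma'}(\B,-)$ preserves direct sums and bounded coherent
complexes.

Over a closed point $z$ we define two $\Sigma$-bimodules of finite length:
\[
H_1=\Ext^1_\Y(\M,\M),\qquad
H_0=\operatorname{im}\bigl(H^1(\Y,\M^D\Lotimes\M)\to H_1\bigr).
\]

\begin{proposition}\label{prop:up}
The following hold over $z$.
\begin{enumerate}
\item $H^i(\Y,\M^D\Lotimes\M)=0$ for $i\ge2$.
\item Restriction to $\pi^{-1}(U)$ identifies $H_1$ with a sub-bimodule of
$\Ext^1_\X(\G,\G)$.
\item Passing to singularity categories gives $H_1/H_0\cong\Ext^1(\N'_\loc,\N'_\loc)$.
\end{enumerate}
If $H_0=0$ for every $z$, then $\Psi$ is fully faithful.
\end{proposition}

\begin{proof}
As $\Y$ is Gorenstein, $R\!\uHom(\M^D\Lotimes\M,\omega)=R\!\uHom(\M,\M\otimes\omega)$. So
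(1) follows from \eqref{eq:duality} and Lemma~\ref{lem:lattice}(1). The same lemma shows
that $H_1$ injects into $H^1(\pi^{-1}U,\uEnd\M)=H^1(U,\uEnd M)$. Together with
Lemma~\ref{lem:local}(1) this gives (2).

By \eqref{eq:approx}, $R\!\uHom_{\Gamma'}(\B,\B)$ is the complex
\[
\mathcal K=[\uHom(\Cs,\M)\to\uHom(\F,\M)]
\]
in degrees $0$ and $1$. The natural map $\M^D\Lotimes\M\to R\!\uHom(\M,\M)$ factors through
$\mathcal K$. The cone of $\M^D\Lotimes\M\to\mathcal K$ is the cone of
$\Cs^\vee\Lotimes\M\to\uHom(\Cs,\M)$. It has finite support and lies in degrees $\le0$. So
$H^i(\M^D\Lotimes\M)\to H^i(\Y,\mathcal K)$ is surjective for $i\ge1$. By (1) we get
$H^{\ge2}(\Y,\mathcal K)=0$.

There is also a distinguished triangle
\[
\mathcal K\to\tau_{\le1}R\!\uHom(\M,\M)\to\uExt^1(\Cs,\M)[-1]\to,
\]
and $\uExt^1(\Cs,\M)=\uExt^1(\Cs,\Cs)$. Taking cohomology gives $H^0(\Y,\mathcal K)=\Sigma$
and an exact sequence
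\[
0\to H^1(\Y,\mathcal K)\to H_1\to\Ext^1(\Cs_\loc,\Cs_\loc)\to0 .
\]
Hence $H^1(\Y,\mathcal K)=H_0$, and (3) follows.

If $H_0=0$ for all $z$, then $\Sigma\to R\pi_*\mathcal K$ is an isomorphism. The unit of the
adjunction can be tested over affine open subsets of $Z$, where $\Sigma$ is a generator. So
the unit is an isomorphism.
\end{proof}

\section{Almost split sequences along the minimal model program}\label{sec:defect}
In this section $\Lambda$ is the Auslander order of a fixed $\QQ$-factorial terminal
threefold $X_0$ over $S$, and $\Ss$ and $\tau$ are as in \S\ref{sec:cA1}. The intermediate
models may have singularities of any terminal type. The next definition records the part of
the structure at the $cA_1$ points of $X_0$ which survives on them.

\begin{definition}\label{def:good}
Let $X$ be a $\QQ$-factorial terminal threefold over $S$, let $\N$ be a CM generator on
$\X$, and put $\Gamma=\uEnd(\N)$. An exact functor $\Phi:D(\Lambda)\to D(\Gamma)$ is
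\emph{good} if it satisfies the following two conditions.
\begin{itemize}
\item[($\alpha$)] $\Phi$ is $S$-linear and fully faithful, preserves perfect complexes,
sends $\Os_\Lambda$ to $\Os_\Gamma$, and has a right adjoint which preserves bounded
coherent complexes.
\item[($\beta$)] There is a $\tau$-stable subset $J\subset\Ss$, together with
indecomposables $N_s$ and non-split exact sequences
\[
\eta_s:0\to N_{\tau s}\to E_s\to N_s\to0\qquad(s\in J)
\]
in $\add\N_\loc$, such that
\begin{itemize}
\item[($\beta$1)] $\Phi(s)\cong F(\eta_s)$;
\item[($\beta$2)] $\eta_s$ is a pullback of every nonzero element of
$\Ext^1(\N_\loc,N_{\tau s})$;
\item[($\beta$3)] every indecomposable $N\in\add\N_\loc$ with $\Ext^1(\N_\loc,N)\ne0$ is
isomorphic to some $N_s$.
\end{itemize}
\end{itemize}
\end{definition}

By \S\ref{sec:cA1}, the identity functor of $D(\Lambda)$ is good, with $J=\Ss$. Goodness is
not affected by the Morita equivalence which replaces $\N$ by $\G$.

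\begin{proposition}\label{prop:step}
Let $\Phi:D(\Lambda)\to D(\Gamma)$ be good, and consider a step from $X$ to $Y$. Then
$\Phi'=\Psi\circ Rf_*\circ\Phi:D(\Lambda)\to D(\Gamma')$ is good.
\end{proposition}

\begin{proof}
All of ($\alpha$) except full faithfulness was established in \S\ref{sec:down} and
\S\ref{sec:up}. For $s\in J$ put
\[
Q_s=e\Phi'(s)\in D^b(\Y),\qquad\text{and let}\qquad J'=\{s\in J\mid Q_s=0\}.
\]
Fix a closed point $z\in Z$ and work over $z$. We consider those $s\in J$ for which $N_s$
lies above $z$. They form a $\tau$-stable set, since $\eta_s$ does not split. The equality
$\End(\G)=\End(\M)$ gives an equivalence $\add\G\to\add\M$, which we denote by
$G\mapsto\M(G)$.

\begin{step}\label{st:1}
\emph{Description of $Q_s$.}
By Lemma~\ref{lem:local}, $\eta_s$ is represented by a non-split exact sequence
\begin{equation}\label{eq:global}
0\to G_{\tau s}\to P_s\to G_s\to0
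\end{equation}
in $\add\G$ with indecomposable end terms. By ($\beta$1) and the same lemma, applying
$\Hom(\G,-)$ to \eqref{eq:global} gives a projective resolution of the finite length module
$Rf_*\Phi(s)$. So $Q_s$ is supported on $Y_z$ and is the complex
\begin{equation}\label{eq:Q}
\M(G_{\tau s})\to\M(P_s)\to\M(G_s)
\end{equation}
in degrees $-2,-1,0$. Moreover $\Phi'(s)$ is obtained by applying $\uHom(\N',-)$ termwise to
\eqref{eq:Q}.
\end{step}

\begin{step}\label{st:2}
\emph{We have $s\in J'$ if and only if $\eta_s\in H_1$.}
If \eqref{eq:Q} is a short exact sequence, its class restricts to $\eta_s$ on $\pi^{-1}(U)$.

Conversely, suppose $0\to\M(G_{\tau s})\to\mathcal E\to\M(G_s)\to0$ restricts to $\eta_s$.
On $\pi^{-1}(U)$ this sequence is isomorphic to \eqref{eq:Q}. By
Lemma~\ref{lem:lattice}(1) we have
$\Ext^1_{Y_z}(\mathcal E,\M)=\Ext^1_{Y_z}(\M,\mathcal E)=0$. So the isomorphism of middle
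terms and its inverse both extend to $\Y$. All sheaves involved are torsion-free, so the two
complexes are isomorphic, and $Q_s=0$.
\end{step}

\begin{step}\label{st:3}
\emph{The set $J'$ is $\tau$-stable.}
Let $L$ be a line bundle on $\Y$. We have $R\!\uHom(\N',L)=\uHom(\N',L)$. Let
$K\in D^b(\Lambda)$ be the image of this module under the right adjoint of $\Phi'$. Then
$\RHom(Q_s,L)=\RHom(s,K)$. Lemma~\ref{lem:numerical} and Serre duality now give
\[
\chi(Q_s\otimes L)=\chi(Q_{\tau s}\otimes L)\qquad\text{for all }L .
\]

Assume $Q_{\tau s}=0$, so that these numbers are zero. The first map in \eqref{eq:Q} is
injective. The kernel of the second map is torsion-free and agrees with $\M(G_{\tau s})$
outside $Y_z$. Hence $\Hs^{-1}(Q_s)$ is a subsheaf of $\Hs^1_{Y_z}(\M)$. On the other hand
$\Hs^0(Q_s)$ is a quotient of $\M$. By Lemma~\ref{lem:lattice}(2) both sheaves vanish. So
$Q_s=0$.
\end{step}

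\begin{step}\label{st:4}
\emph{We have $H_0=0$.}
For $G\in\add\G$, let $H_0(G)$ be the image of
\[
H^1(\Y,\M^D\Lotimes\M(G))\to\Ext^1_\Y(\M,\M(G))\subset\Ext^1_\X(\G,G).
\]
This is a covariant functor of $G$. Suppose it is nonzero. By Nakayama's lemma there are an
indecomposable $G$ and an element $\zeta\in H_0(G)$ which is not in the image of
$H_0(G')\to H_0(G)$ for any radical morphism $G'\to G$.

By ($\beta$3) and Lemma~\ref{lem:local} we may take $G=G_s$ with $s\in J$. By ($\beta$2),
$\eta_{\tau s}$ is a pullback of $\zeta$. By Lemma~\ref{lem:local}(2) this pullback can be
taken along a morphism in $\add\G$. Hence $\eta_{\tau s}\in H_1$, and Steps \ref{st:2} and
\ref{st:3} give $s\in J'$.

Thus \eqref{eq:Q} is a short exact sequence. By Proposition~\ref{prop:up}(1), the map
$H_0(P_s)\to H_0(G_s)$ is surjective. But $P_s\to G_s$ is radical, because $G_s$ is
indecomposable and \eqref{eq:global} does not split. This contradicts the choice of $\zeta$.

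It follows from Proposition~\ref{prop:up} that $\Psi$ is fully faithful, and hence so is
$\Phi'$.
\end{step}

\begin{step}
\emph{Condition {\rm($\beta$)} holds for $\Phi'$ with the set $J'$.}
For $G\in\add\G$, let $\rho G\to\M(G)_\loc$ be a CM approximation. Its kernel is free, and
it is functorial in the stable category. The modules $\rho G$ and the free modules generate
$\add\N'_\loc$ under sums and summands. By Step~\ref{st:4} and Proposition~\ref{prop:up},
\begin{equation}\label{eq:newext}
\Ext^1(\N'_\loc,\rho G)=\Ext^1_\Y(\M,\M(G))\subset\Ext^1_\X(\G,G),
\end{equation}
compatibly with pullback along morphisms in $\add\G$. Let $G$ be indecomposable. By
($\beta$2), ($\beta$3) and Step~\ref{st:2}, the left side of \eqref{eq:newext} is nonzero
precisely when $G\cong G_{\tau s}$ for some $s\in J'$.

Let $s\in J'$. The short exact sequence \eqref{eq:Q} defines a nonzero class
$\eta'_s\in\Ext^1(\rho G_s,\rho G_{\tau s})$. Its middle term is stably isomorphic to
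$\rho P_s$, so it lies in $\add\N'_\loc$. By Step~\ref{st:1}, $\Phi'(s)$ is the image of the
connecting map
\[
\uHom(\N',\M(G_s))\to\uExt^1(\N',\M(G_{\tau s})).
\]
Every map from $\N'_\loc$ to $\M(G_s)_\loc$ factors through $\rho G_s$. Therefore
$\Phi'(s)\cong F(\eta'_s)$.

By \eqref{eq:newext} and ($\beta$2), $\eta'_s$ is a pullback of every nonzero element of
$\Ext^1(\N'_\loc,\rho G_{\tau s})$. So this module has simple socle $F(\eta'_s)$. This has
two consequences. First, in a decomposition of $\rho G_{\tau s}$ into indecomposables,
exactly one summand $A_s$ satisfies $\Ext^1(\N'_\loc,A_s)\ne0$. Second, splitting off the
projective cover of $F(\eta'_s)$ gives $\rho G_s=B_s\oplus B'$, where $B_s$ is
indecomposable and $\eta'_s$ vanishes on $B'$. After removing split summands, $\eta'_s$
becomes
\[
0\to A_s\to E'_s\to B_s\to0 .
\]

It remains to identify $A_s$ with $B_{\tau s}$. By \eqref{eq:ext2} and full faithfulness,
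$\Ext^2(F(\eta'_s),F(\eta'_{\tau s}))\ne0$. Hence the projective module
$\Hom(\N'_\loc,A_s)$ maps nontrivially to the simple module $F(\eta'_{\tau s})$, whose
projective cover is $\Hom(\N'_\loc,B_{\tau s})$. Thus $A_s\cong B_{\tau s}$, and
($\beta$1)--($\beta$3) hold with $N'_s=B_s$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $S$ is projective, and run a minimal model program for $Y$ over $S$. It
ends with a minimal model over $S$, since $Y$ is birational to one. This model is joined to
$X$ by flops over $S$ \cite{Ka08}. (For the relative statement, apply \cite{Ka08} with
boundary one half of the pullback of a general, sufficiently ample divisor on $S$.)

Reading these operations backwards gives a chain of steps from $X_0=X$ to $Y$. We start with
the identity functor and apply Proposition~\ref{prop:step} repeatedly. This gives a good
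functor $D(\Lambda)\to D(\uEnd(\N))$ for a CM generator $\N$ on $Y$. As $Y$ is smooth, $\N$
is a vector bundle and $e:D(\uEnd(\N))\to D(Y)$ is an equivalence. The composition has the
required properties.

In general, choose a projective compactification $\bar S$ of $S$. Choose projective
compactifications $\bar X$ and $\bar Y$ over $\bar S$ which are smooth at the added points.
Replace $\bar X$ by the output of a minimal model program over $\bar S$. This changes
nothing over $S$, because $K_X$ is nef there. Now apply the projective case and restrict all
sheaves and functors to the preimages of $S$. The restricted functors are still fully
faithful, since for each step this was verified locally on its base $Z$.
\end{proof}

\section{Example}\label{sec:example}
Let $X$ be a $\QQ$-factorial threefold whose singular points are nodes, for instance a
quintic in $\mathbb P^4$ with a single node. Let $\widetilde X\to X$ be the blowup of the
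nodes, with exceptional quadrics $E_1,\dots,E_t$. It is a chain of $t$ steps.

The formal neighbourhood of $E_i$ is that of the zero section in the total space of
$\Os(-1,-1)$ over $\mathbb P^1\times\mathbb P^1$. There, the sheaf $\M$ of
Lemma~\ref{lem:lattice} is a sum of copies of $\Os$, $\Os(-1,0)$ and $\Os(0,-1)$. These line
bundles are left orthogonal to $\Os_{E_i}(E_i)$. Together with $\Os_{E_i}(E_i)$ they
generate $\Os(-1,-1)$, and hence the whole local derived category. So
\[
D^b(\Lambda)\cong{}^\perp\langle\Os_{E_1}(E_1),\dots,\Os_{E_t}(E_t)\rangle
\subset D^b(\widetilde X).
\]
By Corollary~\ref{cor:res}, this category embeds in $D^b(Y)$ for every projective resolution
$Y\to X$. The same then holds for the smaller resolutions of \cite{KS,CGL}, which are
obtained by removing one more exceptional object at each node.

Such a $Y$ need not dominate $\widetilde X$. Take $t=1$, shrink $X$ around the node, and
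blow up a smooth curve which meets $E_1$ transversally at one point. The anticanonical class
is then nef over $X$, and it vanishes exactly on the strict transforms of the two rulings
through that point. Flopping these curves gives a projective resolution of $X$ with no
morphism to $\widetilde X$ over $X$.

Finally we justify Remark~\ref{rem:sharp}. At a node the almost split sequences are
$0\to I'\to\Os^{\oplus2}\to I\to0$ and its reverse, where $I$ and $I'$ are the ideals
$(x,z\pm w)$. So the corresponding simple $\Lambda$-modules are exceptional objects. On a
small resolution, every nonzero object supported on the exceptional curve has a nonzero
self-extension in degree three, by Serre duality. Hence $D^b(\Lambda)$ has no $X$-linear
embedding in the derived category of a small resolution. This applies both to the
non-projective small resolutions of a factorial nodal threefold and to the projective small
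resolutions of the conifold.

\end{document}
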